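\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\calclayout

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kket}[1]{|#1\rangle\!\rangle}
\newcommand{\CH}{C^{\mathrm{H}}}
\newcommand{\CL}{C^{\mathrm{L}}}

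\title[Conformal bootstrap for the $\bH^{3}$ model]{Conformal bootstrap for the $\bH^{3}$ Wess--Zumino--Witten model, and crossing symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Wess--Zumino--Witten model whose target is the hyperbolic space $\bH^{3}$ is the basic example of a conformal field theory with a current algebra symmetry and a continuous spectrum.
Its solution was predicted by Gaw\k{e}dzki and Teschner: the four-point function should be an integral, over the principal series of $\mathrm{SL}(2,\bC)$, of explicit structure constants times affine conformal blocks.
Guillarmou, Kupiainen and Rhodes have constructed the model from the Gaussian free field, which turns this prediction into a mathematical problem.

We prove the bootstrap formula for the four-point function on the sphere.
It holds at every level $k>3$, for all spins covered by the probabilistic construction for which no discrete terms are predicted, for every cross-ratio in the punctured unit disk, and for all generic values of the isospin variables.
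We also prove that the affine blocks converge for almost every internal spin, and that the bootstrap integral is crossing symmetric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
\subsubsection*{Conformal bootstrap}
A two-dimensional conformal field theory (CFT) can be approached through a path integral or through the conformal bootstrap~\cite{BPZ}.
In the bootstrap, one specifies a spectrum and a set of structure constants.
A four-point function is then a sum over the spectrum of two structure constants times the squared modulus of a conformal block, a function determined by the symmetry algebra alone.
It is a basic problem to show that the two approaches agree.

For Liouville CFT, whose symmetry algebra is the Virasoro algebra, this problem has been solved.
The path integral was defined in terms of the Gaussian free field (GFF) in~\cite{DKRV}, the structure constants were computed in~\cite{KRV19,KRV20}, and the bootstrap was established in~\cite{GKRV,GKRVSegal}.

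\subsubsection*{Wess--Zumino--Witten models}
Wess--Zumino--Witten (WZW) models have the larger symmetry of an affine Lie algebra, and their conformal blocks obey the Knizhnik--Zamolodchikov (KZ) equation~\cite{KZ}.
The model with target $\bH^{3}=\mathrm{SL}(2,\bC)/\mathrm{SU}(2)$, which we call the $\bH^{3}$ model, appears in the path integral description of coset theories~\cite{GK} and in string theory on $\mathrm{AdS}_{3}$~\cite{MO}.
Gaw\k{e}dzki~\cite{Gaw} predicted that its spectrum consists of the spins $j\in-\frac12+\ii\bR$.
Teschner proposed the structure constants~\cite{Tes99} and the factorization of the four-point function~\cite{Tes00}, and argued that its crossing symmetry reduces to that of Liouville CFT~\cite{Tes01}.

\subsubsection*{Probabilistic construction}
Guillarmou, Kupiainen and Rhodes~\cite{GKR} constructed the path integral of the $\bH^{3}$ model for levels $k>3$.
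They also proved the correspondence of Ribault and Teschner~\cite{RT} (see also~\cite{HS}), by which an $n$-point function of the $\bH^{3}$ model on the sphere is a $(2n-2)$-point function of Liouville CFT.
To our knowledge, the bootstrap formula for this path integral has remained open.
We prove it for the four-point function.

\subsection{The $\bH^{3}$ model}
We fix $k>3$ and put $b=(k-2)^{-1/2}\in(0,1)$ and $Q=b+b^{-1}$.
Let $X$ be the GFF on $\bC$ with covariance $\log(|x|_{+}|y|_{+}/|x-y|)$, where $|x|_{+}=\max(|x|,1)$, and let
\[
M(dx)=e^{2bX(x)-2b^{2}\bE[X(x)^{2}]}\,d^{2}x
\]
be its Gaussian multiplicative chaos.

A primary field carries a spin $j$ and an isospin variable $\mu\in\bC\setminus\{0\}$, and has the conformal weight $\Delta_{j}=-b^{2}j(j+1)$.
Throughout the paper, we abbreviate $a_{l}=j_{l}+1$.

\begin{defn}
Let $z_{1},\dots,z_{n}\in\bC$ be distinct, $\sum_{l}\mu_{l}=0$, $j_{l}<-\frac12$, and $s:=\sum_{l}a_{l}-1>0$.
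The \emph{$n$-point function of the $\bH^{3}$ model} is
\begin{align}
\label{eq:H3}
\Omega_{n}={}&\Gamma(s)\prod_{l}|\mu_{l}|^{2a_{l}}\prod_{l<m}|z_{l}-z_{m}|^{-4b^{2}a_{l}a_{m}}\\
&\times\bE\Biggl[\biggl(\int_{\bC}\Bigl|\sum_{l}\frac{\mu_{l}}{x-z_{l}}\Bigr|^{2}\prod_{l}\Bigl(\frac{|x|_{+}}{|x-z_{l}|}\Bigr)^{4b^{2}a_{l}}M(dx)\biggr)^{-s}\Biggr].\notag
\end{align}
For $z_{n}=\infty$, it is the limit of $|z_{n}|^{4\Delta_{j_{n}}}\Omega_{n}$.
\end{defn}

This is the coefficient of $\delta(\sum_{l}\mu_{l})$ in the correlation function of~\cite[Theorem~1.1]{GKR}.
We have removed an overall constant and the Weyl factor of the background metric, and multiplied each field by $|\mu|^{2j+2}$ times a function of $j$, as in~\cite{RT}.

For $n=4$, we take $(z_{1},z_{2},z_{3},z_{4})=(0,z,1,\infty)$ and write $\Omega_{4}(z,\mu)$.
Two points $y_{1},y_{2}$ are defined, up to their order, by
\begin{equation}
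\label{eq:zeros}
\frac{\mu_{1}}{x}+\frac{\mu_{2}}{x-z}+\frac{\mu_{3}}{x-1}=-\mu_{4}\frac{(x-y_{1})(x-y_{2})}{x(x-z)(x-1)}.
\end{equation}
They differ from $0,z,1$ because no $\mu_{l}$ vanishes.
We call $\mu$ \emph{generic} if $y_{1}\neq y_{2}$.

\subsection{Summary of the results}
We assume that
\begin{equation}
\label{eq:range}
j_{1},\dots,j_{4}<-\tfrac12,\qquad j_{1}+j_{2}>-\tfrac32,\qquad j_{3}+j_{4}>-\tfrac32 .
\end{equation}
In particular, $0<a_{l}<\frac12$ for $l=1,\dots,4$.

We first recall the structure constants.
Put $\ell(x)=\Gamma(x)/\Gamma(1-x)$, and let $\Upsilon$ be the entire function given for $0<\mathrm{Re}\,x<Q$ by
\[
\log\Upsilon(x)=\int_{0}^{\infty}\Bigl[\bigl(\tfrac Q2-x\bigr)^{2}e^{-t}-\frac{\sinh^{2}((\frac Q2-x)\frac t2)}{\sinh\frac{bt}{2}\sinh\frac{t}{2b}}\Bigr]\frac{dt}{t}.
\]
Its standard functional equations show that $W(x):=\Upsilon(bx+b^{-1})$ satisfies
\begin{equation}
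\label{eq:W}
W(x)=\ell(x)\,b^{2x-1}\,\Upsilon(bx),\qquad\Upsilon(bx)=W(1-x).
\end{equation}
With $s=a_{1}+a_{2}+a_{3}-1$, Teschner's structure constant reads, in our normalization,
\begin{equation}
\label{eq:CH}
\CH(j_{1},j_{2},j_{3})=\frac{\Upsilon'(0)}{b}\,\frac{\bigl(\pi\ell(b^{2})b^{-2b^{2}}\bigr)^{-s}}{W(s)}\prod_{l=1}^{3}\frac{W(2a_{l})}{W(s+1-2a_{l})}.
\end{equation}
For spins $j_{1},j_{2},j$ and $a=j+1$, we set
\begin{equation}
\label{eq:psi}
\psi_{+}(\xi)=\xi^{a_{1}}(1-\xi)^{a_{2}}\,{}_{2}F_{1}(a_{1}+a_{2}-a,\,a_{1}+a_{2}+a-1;\,2a_{1};\,\xi),
\end{equation}
and define $\psi_{-}$ by the same formula with $a_{1}$ replaced by $1-a_{1}$.
We also set
\[
d_{+}=\frac{\ell(a_{1}+a_{2}-a)\,\ell(a_{1}+a_{2}+a-1)\,\ell(a_{1}-a_{2}+a)}{\ell(2a_{1})},\qquad
d_{-}=\frac{\ell(a_{2}-a_{1}+a)}{\ell(2-2a_{1})}.
\]
The combination $\sum_{\epsilon=\pm}d_{\epsilon}\psi_{\epsilon}(\xi)\psi_{\epsilon}(\ol{\xi})$ is the Clebsch--Gordan coefficient of $\mathrm{SL}(2,\bC)$ in the variables $\mu$~\cite{RT}.
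We write
\[
c_{\epsilon}(j_{1},j_{2};j)=\CH(j_{1},j_{2},j)\,d_{\epsilon}.
\]

Next, we recall the conformal blocks.
On the hyperplane $\sum_{l}\mu_{l}=0$, we use the coordinates
\[
\nu=\mu_{1}+\mu_{2},\qquad\xi=\frac{\mu_{1}}{\mu_{1}+\mu_{2}},\qquad\xi'=\frac{\mu_{4}}{\mu_{3}+\mu_{4}}.
\]
A prime on $\psi_{\epsilon}$, and on related objects below, means that $(j_{1},j_{2})$ is replaced by $(j_{4},j_{3})$.
The KZ equation is
\begin{equation}
\label{eq:KZ}
\partial_{z}\Psi=b^{2}\Bigl(\frac{H_{12}}{z}+\frac{H_{23}}{z-1}\Bigr)\Psi,
\end{equation}
where
\[
H_{lm}=\mu_{l}\mu_{m}\Bigl[(\partial_{\mu_{l}}-\partial_{\mu_{m}})^{2}-\frac{j_{l}(j_{l}+1)}{\mu_{l}^{2}}-\frac{j_{m}(j_{m}+1)}{\mu_{m}^{2}}\Bigr].
\]

\begin{defn}
\label{defn:block}
Let $j=-\frac12+\ii p$ with $p>0$, and $\epsilon,\epsilon'\in\{\pm\}$.
The \emph{affine conformal block} $\Psi^{\epsilon\epsilon'}_{j}$ is the formal solution
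\[
\Psi^{\epsilon\epsilon'}_{j}(z,\mu)=\nu\,z^{\Delta_{j}-\Delta_{j_{1}}-\Delta_{j_{2}}}\sum_{N\geq0}z^{N}\Psi_{N}(\xi,\xi')
\]
of \eqref{eq:KZ} such that $\Psi_{0}=\psi_{\epsilon}(\xi)\psi'_{\epsilon'}(\xi')$ and each $\Psi_{N}$ is the image of $\Psi_{0}$ under a differential operator with rational coefficients.
\end{defn}

We will see in Proposition~\ref{prop:blocks} that there is exactly one such series.
The characterization of blocks as series solutions of the KZ equation follows~\cite{Tes00,RT}.
The condition on $\Psi_{N}$ reflects the fact that the currents act on three-point functions by differential operators.

Our main result is the following.

\begin{thm}
\label{thm:main}
Let $k>3$ and assume \eqref{eq:range}.
\begin{enumerate}
\item For almost every $p>0$, the four series $\Psi^{\epsilon\epsilon'}_{j}$ converge when $0<|\xi|,|\xi'|<1$ and $z\neq0$ is small enough.
They continue analytically, as multivalued functions, to the region
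\begin{equation}
\label{eq:region}
0<|y_{1}|<|z|<1<|y_{2}|,
\end{equation}
and from there, with $z$ fixed, along every path of generic $\mu$.
\item For every $0<|z|<1$ and every generic $\mu$,
\begin{equation}
\label{eq:bootstrap}
\Omega_{4}(z,\mu)=\sum_{\epsilon,\epsilon'=\pm}\int_{0}^{\infty}c_{\epsilon}(j_{1},j_{2};j)\,c_{\epsilon'}(j_{4},j_{3};-1-j)\,\bigl|\Psi^{\epsilon\epsilon'}_{j}(z,\mu)\bigr|^{2}\,\frac{dp}{2\pi},
\end{equation}
where $j=-\frac12+\ii p$ and all blocks are continued along a common path as in (1), which is arbitrary.
Each of the four integrals converges absolutely.
\end{enumerate}
\end{thm}

\begin{cor}[Crossing symmetry]
\label{cor:crossing}
Assume in addition that $j_{2}+j_{3}>-\frac32$ and $j_{1}+j_{4}>-\frac32$.
If $|z|<1$ and $|1-z|<1$, the right-hand side of \eqref{eq:bootstrap} is unchanged when $z$ is replaced by $1-z$ and $(j_{1},\mu_{1})$ is exchanged with $(j_{3},\mu_{3})$.
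\end{cor}

\subsection{Discussion}
\subsubsection*{Relation to other work}
The route from Liouville CFT to \eqref{eq:bootstrap} is due to Ribault and Teschner~\cite{RT}, who matched the structure constants and the formal blocks of the two theories.
The computations in Section~\ref{sect:formal} follow theirs.
Our rigorous inputs are the correspondence of~\cite{GKR}, the results of~\cite{KRV19,KRV20}, and the spectral decomposition of~\cite{GKRV}.

The bootstrap theorem for arbitrary surfaces in~\cite{GKRVSegal} does not apply to the six-point function that arises here.
It imposes a lower bound on the total charge of each piece of a pants decomposition, and any piece containing one of our two negative charges violates this bound.
We can cut the sphere only once, with three insertions on each side, and this leaves two difficulties.
First, the coefficients $c_{+}$ and $c_{-}$ have a negative ratio, so the Hilbert space norm does not directly bound the individual blocks.
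Second, a circle $\{|x|=r\}$ that separates the insertions in the required way exists only for some $\mu$.
Section~\ref{sect:analytic} resolves both by using that the null-vector equations have order two in one variable and order one in all others.

Virasoro blocks have recently been constructed as holomorphic sections over Teichm\"uller space~\cite{BGKRX}.
We do not use that construction.

\subsubsection*{Range of the spins}
The factorization over the principal series alone is predicted when $|j_{1}+j_{2}+1|$, $|j_{1}-j_{2}|$, $|j_{3}+j_{4}+1|$ and $|j_{3}-j_{4}|$ are all less than $\frac12$~\cite{Tes00}.
For the spins $j_{l}<-\frac12$ of the probabilistic construction, this is exactly \eqref{eq:range}.
Beyond this range, discrete terms are expected, and we do not treat them.

\subsubsection*{Other formulations}
We work with the variables $\mu$, in which the model is constructed.
The original papers~\cite{Tes00,Tes01} use the Fourier dual variables, and we do not justify taking the Fourier transform of \eqref{eq:bootstrap} block by block.
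Correlation functions with more points or in higher genus are not treated either.

\subsection*{Organization of the paper}
Section~\ref{sect:Liouville} collects the known results that we use.
In Section~\ref{sect:formal}, we compute the three-point function and construct the blocks as formal series.
Section~\ref{sect:analytic} establishes their convergence and analytic continuation, and completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:crossing}.

\section{Liouville conformal field theory}
\label{sect:Liouville}
\subsection{Definition}
For distinct points $x_{i}\in\bC$ and real charges $\alpha_{i}<Q$ such that $s=(\sum_{i}\alpha_{i}-2Q)/(2b)>0$, the Liouville correlation function with unit cosmological constant is
\begin{align}
\label{eq:Liouville}
\Bigl\langle\prod_{i}V_{\alpha_{i}}(x_{i})\Bigr\rangle={}&\frac{\Gamma(s)}{b}\prod_{i<i'}|x_{i}-x_{i'}|^{-\alpha_{i}\alpha_{i'}}\\
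&\times\bE\Biggl[\biggl(\int_{\bC}\prod_{i}\Bigl(\frac{|x|_{+}}{|x-x_{i}|}\Bigr)^{2b\alpha_{i}}\frac{M(dx)}{|x|_{+}^{4}}\biggr)^{-s}\Biggr].\notag
\end{align}
This is the normalization of~\cite{KRV20}.
It is M\"obius covariant with the weights $h(\alpha)=\frac{\alpha}{2}(Q-\frac{\alpha}{2})$~\cite{DKRV}, and $V_{\alpha}(\infty)$ stands for the limit of $|x|^{4h(\alpha)}V_{\alpha}(x)$.

The DOZZ formula~\cite{KRV20} states that $\langle V_{\alpha_{1}}(0)V_{\alpha_{2}}(1)V_{\alpha_{3}}(\infty)\rangle$ equals
\begin{equation}
\label{eq:DOZZ}
\CL(\alpha_{1},\alpha_{2},\alpha_{3})=\Upsilon'(0)\frac{\bigl(\pi\ell(b^{2})b^{2-2b^{2}}\bigr)^{-s}}{\Upsilon(bs)}\prod_{i=1}^{3}\frac{\Upsilon(\alpha_{i})}{\Upsilon(bs+Q-\alpha_{i})}.
\end{equation}

A correlation function \eqref{eq:Liouville} containing $V_{-1/b}(y)$ satisfies the Belavin--Polyakov--Zamolodchikov (BPZ) equation~\cite{KRV19}: it is annihilated by
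\begin{equation}
\label{eq:BPZ}
b^{2}\partial_{y}^{2}+\sum_{i}\Bigl(\frac{h(\alpha_{i})}{(y-x_{i})^{2}}+\frac{1}{y-x_{i}}\partial_{x_{i}}\Bigr),
\end{equation}
where the sum runs over the other finite insertion points.
All derivatives in complex variables are Wirtinger derivatives.

\subsection{Spectral decomposition}
For $P>0$, let $\cV_{P}=\bigoplus_{N\geq0}\cV_{P}[N]$ be the Verma module of the Virasoro algebra $(L_{n})_{n\in\bZ}$ with central charge $\mathsf{c}=1+6Q^{2}$ and highest weight $h_{P}=h(Q+\ii P)=(Q^{2}+P^{2})/4$.
Its Shapovalov bilinear form $(\cdot,\cdot)$, normalized on the highest weight vector $v$, is positive definite on real vectors.
We give $\cV_{P}$ the corresponding Hermitian norm.

Given points $x=(x_{1},\dots,x_{m})$ with charges $\alpha_{1},\dots,\alpha_{m}$, we put
\[
\cL_{n}=\sum_{i}\bigl(x_{i}^{n+1}\partial_{x_{i}}+(n+1)h(\alpha_{i})x_{i}^{n}\bigr).
\]
A holomorphic function $g(x)$ determines a unique function $\ket{g}(x)$ with values in $\prod_{N}\cV_{P}[N]$ such that
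\begin{equation}
\label{eq:Ward}
(v,\ket{g})=g,\qquad L_{n}\ket{g}=\cL_{n}\ket{g},\quad n\geq1.
\end{equation}
Likewise, a smooth function $G(x)$ determines $\kket{G}(x)\in\prod_{N,\tilde N}\cV_{P}[N]\otimes\cV_{P}[\tilde N]$, where $\cL_{n}$ is used for the first factor and $\ol{\cL_{n}}$ for the second.
In particular, $\kket{g\ol{g}}=\ket{g}\otimes\ol{\ket{g}}$.

The next theorem combines reflection positivity, the spectral resolution of the Liouville Hamiltonian, and the conformal Ward identities.
These are proved in~\cite[Sections~3, 6 and~7]{GKRV}; see also~\cite{BGKRV} for the Virasoro structure of the eigenstates and their analyticity.
The correlation functions of~\cite{GKRV} are half of \eqref{eq:Liouville}, which accounts for the constant $1/(4\pi)$ below.

\begin{thm}[Guillarmou--Kupiainen--Rhodes--Vargas]
\label{thm:GKRV}
Let $x_{1},\dots,x_{m}$ be distinct points of the unit disk $\bD$, with charges $\alpha_{i}<Q$ such that $\sum_{i}\alpha_{i}>Q$.
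\begin{enumerate}
\item The function $\alpha\mapsto G_{\alpha}(x)=\langle V_{\alpha}(\infty)\prod_{i}V_{\alpha_{i}}(x_{i})\rangle$ extends holomorphically to the strip $2Q-\sum_{i}\alpha_{i}<\mathrm{Re}\,\alpha<Q$, and has boundary values $G_{Q+\ii P}(x)$ for almost every $P>0$.
\item We have $\int_{0}^{\infty}\bigl\|\kket{G_{Q+\ii P}}(x)\bigr\|^{2}\,dP<\infty$.
\item If $(x'_{i},\alpha'_{i})$ is a second such family, with function $G'_{\alpha}$, then
\begin{align*}
&\Bigl\langle\prod_{i}V_{\alpha_{i}}(x_{i})\prod_{i}|x'_{i}|^{-4h(\alpha'_{i})}V_{\alpha'_{i}}(1/\ol{x'_{i}})\Bigr\rangle\\
&\qquad=\int_{0}^{\infty}\Bigl(\kket{G_{Q+\ii P}}(x),\,\ol{\kket{G'_{Q+\ii P}}(x')}\Bigr)\frac{dP}{4\pi}.
\end{align*}
A point $x'_{i}=0$ contributes $V_{\alpha'_{i}}(\infty)$ to the left-hand side.
\end{enumerate}
\end{thm}

We need only $m=2$ and $m=3$.
For $m=2$ and $g=(x_{2}-x_{1})^{h_{P}-h(\alpha_{1})-h(\alpha_{2})}$, part (2) says that
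\begin{equation}
\label{eq:two_point_norm}
\int_{0}^{\infty}|\CL(\alpha_{1},\alpha_{2},Q+\ii P)|^{2}\,\bigl\|\ket{g}(0,r)\bigr\|^{4}\,dP<\infty,\qquad0<r<1.
\end{equation}

\subsection{Correspondence with the $\bH^{3}$ model}
From now on, we put
\[
\alpha_{l}=2ba_{l}+b^{-1},\qquad h_{l}=h(\alpha_{l})=\Delta_{j_{l}}+\tfrac k4,\qquad h_{0}=h(-b^{-1})=1-\tfrac{3k}{4}.
\]
The spin $j=-\frac12+\ii p$ then corresponds to the charge $Q+\ii P$ with $P=2bp$.

\begin{prop}[\cite{RT,GKR}]
\label{prop:RT}
Let $z_{n}=\infty$, and suppose that the zeros $y_{1},\dots,y_{n-2}$ of $\sum_{l<n}\mu_{l}/(x-z_{l})$ are distinct.
Then
\begin{equation}
\label{eq:RT}
\Omega_{n}=b\,|\mu_{n}\Theta|^{2}\,\Bigl\langle\prod_{l}V_{\alpha_{l}}(z_{l})\prod_{i}V_{-1/b}(y_{i})\Bigr\rangle,
\end{equation}
where, with the products running over the finite points,
\[
\Theta=\biggl(\frac{\prod_{l<m}(z_{l}-z_{m})\prod_{i<i'}(y_{i}-y_{i'})}{\prod_{l,i}(z_{l}-y_{i})}\biggr)^{1/(2b^{2})}.
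\]
\end{prop}

\begin{proof}
We include the computation to fix the constant.
For finite $z_{n}$, write $\sum_{l}\mu_{l}/(x-z_{l})=u\prod_{i}(x-y_{i})/\prod_{l}(x-z_{l})$ with $u=\sum_{l}\mu_{l}z_{l}$.
The exponents $s$ in \eqref{eq:H3} and \eqref{eq:Liouville} agree, and the random integral in \eqref{eq:H3} is $|u|^{2}$ times that in \eqref{eq:Liouville}.
Since $\mu_{l}/u=\prod_{i}(z_{l}-y_{i})/\prod_{m\neq l}(z_{l}-z_{m})$, the product in front of the expectation in \eqref{eq:Liouville} is
\[
|\Theta|^{-2}\prod_{l}|\mu_{l}/u|^{2a_{l}}\prod_{l<m}|z_{l}-z_{m}|^{-4b^{2}a_{l}a_{m}}.
\]
This gives \eqref{eq:RT} with $u$ in place of $\mu_{n}$.
It remains to let $z_{n}\to\infty$.
\end{proof}

For $n=4$, we eliminate the derivatives at $0$ and $1$ from \eqref{eq:BPZ} by translation and scale covariance.
The BPZ operator at $y_{1}$ becomes
\begin{align}
\label{eq:B1}
\cB_{1}={}&b^{2}\partial_{y_{1}}^{2}-\Bigl(\frac{1}{y_{1}}+\frac{1}{y_{1}-1}\Bigr)\partial_{y_{1}}+\frac{h_{4}-h_{1}-h_{2}-h_{3}-2h_{0}}{y_{1}(y_{1}-1)}\\
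&+\frac{h_{1}}{y_{1}^{2}}+\frac{h_{2}}{(y_{1}-z)^{2}}+\frac{h_{3}}{(y_{1}-1)^{2}}+\frac{h_{0}}{(y_{1}-y_{2})^{2}}\notag\\
&+\sum_{w\in\{z,y_{2}\}}\frac{w(w-1)}{y_{1}(y_{1}-1)(y_{1}-w)}\partial_{w},\notag
\end{align}
and $\cB_{2}$ is obtained by exchanging $y_{1}$ and $y_{2}$.
The following is Sklyanin's separation of variables~\cite{Skl}, in the form given in~\cite{Sto} and~\cite[Section~3]{RT}.

\begin{prop}
\label{prop:SoV}
If $\Phi(z,y_{1},y_{2})$ satisfies $\cB_{1}\Phi=\cB_{2}\Phi=0$, then $\mu_{4}\Theta\Phi$, regarded as a function of $(z,\mu)$ through \eqref{eq:zeros}, satisfies \eqref{eq:KZ}.
\end{prop}

This comes from an identity between differential operators with rational coefficients, so it applies to the formal series below as well.

\section{Formal factorization}
\label{sect:formal}
\subsection{Motivating example: three-point case}
We start with the three-point function, which supplies both the coefficients and the leading terms in \eqref{eq:bootstrap}.
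We put
\[
g_{\epsilon}(\eta)=(\eta(1-\eta))^{1/(2b^{2})}\psi_{\epsilon}(\eta),
\]
so that $g_{\epsilon}(\eta)=\eta^{e_{\epsilon}}(1+O(\eta))$ with
\[
e_{+}=a_{1}+\tfrac{1}{2b^{2}},\qquad e_{-}=1-a_{1}+\tfrac{1}{2b^{2}}.
\]
We also introduce the charges $\hat\alpha_{+}=2ba_{1}$ and $\hat\alpha_{-}=2b(1-a_{1})$.
Under \eqref{eq:range}, and since $b<1$, they satisfy
\begin{equation}
\label{eq:hat}
h(\hat\alpha_{\epsilon})=h_{1}+h_{0}+e_{\epsilon},\qquad\hat\alpha_{\epsilon}<Q,\qquad\hat\alpha_{\epsilon}+\alpha_{2}>Q.
\end{equation}

\begin{lem}
\label{lem:constants}
Let $\alpha=2b(j+1)+b^{-1}$.
Then $c_{\epsilon}(j_{1},j_{2};j)=n_{\epsilon}\CL(\hat\alpha_{\epsilon},\alpha_{2},\alpha)$, where $n_{+}=b$ and $n_{-}$ is a finite constant independent of $j$.
\end{lem}

\begin{proof}
Write $A=a_{1}+a_{2}-a$, $B=a_{1}+a_{2}+a-1$, and $C=2a_{1}$.
By \eqref{eq:DOZZ},
\[
\CL(\hat\alpha_{+},\alpha_{2},\alpha)=\frac{\Upsilon'(0)\bigl(\pi\ell(b^{2})b^{2-2b^{2}}\bigr)^{-B}\,\Upsilon(bC)\,W(2a_{2})\,W(2a)}{\Upsilon(bA)\,\Upsilon(bB)\,\Upsilon(b(C-A))\,W(B-C+1)}.
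\]
Converting the four factors $\Upsilon(b\,\cdot)$ into $W$ by \eqref{eq:W} produces the factor $b^{2B-2}d_{+}$.
This proves the claim for $\epsilon=+$ as an identity of meromorphic functions.

We may therefore replace $a_{1}$ by $1-a_{1}$, and obtain $b\,\CL(\hat\alpha_{-},\alpha_{2},\alpha)=c_{+}(-1-j_{1},j_{2};j)$.
In the latter, we use $\ell(x)/W(x)=b^{1-2x}/W(1-x)$ for $x=1-A$ and $x=1-C+A$.
The result is
\[
c_{+}(-1-j_{1},j_{2};j)=\bigl(\pi\ell(b^{2})b^{2-2b^{2}}\bigr)^{C-1}\frac{W(2-C)}{W(C)}\,c_{-}(j_{1},j_{2};j).
\]
The prefactor is finite and non-zero because $0<C<1$ and $b<1$.
\end{proof}

\begin{prop}
\label{prop:three}
Let $j_{1},j_{2}$ be as in \eqref{eq:range}, and let $G_{\alpha}(x_{1},x_{2},y)$ be the function of Theorem~\ref{thm:GKRV} for the charges $(\alpha_{1},\alpha_{2},-1/b)$.
For $\alpha=2b(j+1)+b^{-1}$,
\begin{equation}
\label{eq:three}
G_{\alpha}(0,1,\eta)=\frac1b\sum_{\epsilon=\pm}c_{\epsilon}(j_{1},j_{2};j)\,g_{\epsilon}(\eta)\,g_{\epsilon}(\ol{\eta}).
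\end{equation}
In particular, for $-2-j_{1}-j_{2}<j<-\frac12$, the three-point function at $(0,1,\infty)$ with spins $(j_{1},j_{2},j)$ is
\[
\Omega_{3}=|\nu|^{2}\,\CH(j_{1},j_{2},j)\sum_{\epsilon=\pm}d_{\epsilon}|\psi_{\epsilon}(\xi)|^{2}.
\]
\end{prop}

\begin{proof}
Note that $\alpha_{1}+\alpha_{2}-1/b>Q$, so Theorem~\ref{thm:GKRV} applies.
By analyticity in $\alpha$, it suffices to treat real $j$ in the stated interval for which none of $A$, $B$, $C-A$, $C-B$ is an integer.

The BPZ equation for $G_{\alpha}(0,1,\eta)$ reads
\begin{align*}
\Bigl[b^{2}\partial_{\eta}^{2}-\Bigl(\frac1\eta+\frac{1}{\eta-1}\Bigr)\partial_{\eta}&+\frac{h_{1}}{\eta^{2}}+\frac{h_{2}}{(\eta-1)^{2}}\\
&+\frac{h(\alpha)-h_{1}-h_{2}-h_{0}}{\eta(\eta-1)}\Bigr]G_{\alpha}=0.
\end{align*}
Comparing the exponents at $0$, $1$ and $\infty$, we see that $g_{+}$ and $g_{-}$ form a basis of its holomorphic solutions.
Since $G_{\alpha}$ is real, it is locally a Hermitian form in $(g_{+},g_{-})$.
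It is single valued around $0$ and $e_{+}-e_{-}\notin\bZ$, so this form is diagonal.
By the connection formula for ${}_{2}F_{1}$, single-valuedness around $1$ forces the ratio of the coefficient of $|g_{-}|^{2}$ to that of $|g_{+}|^{2}$ to be
\[
\frac{\ell(C)\,\ell(A-C+1)\,\ell(B-C+1)}{\ell(2-C)\,\ell(A)\,\ell(B)}=\frac{d_{-}}{d_{+}},
\]
exactly as in~\cite{KRV19,KRV20}.

Finally, we let $\eta\to0$ in \eqref{eq:Liouville}.
The random integral converges almost surely.
It is bounded below by a constant times the $M$-mass of a fixed disk, which has all negative moments.
Hence
\[
|\eta|^{-2e_{+}}G_{\alpha}(0,1,\eta)\to\CL(\hat\alpha_{+},\alpha_{2},\alpha),
\]
and Lemma~\ref{lem:constants} gives \eqref{eq:three}.
The formula for $\Omega_{3}$ follows from Proposition~\ref{prop:RT}, in which $y_{1}=\xi$.
\end{proof}

For $j=-\frac12+\ii p$, the parameters $A$ and $B$ are complex conjugate.
Thus $g_{\epsilon}(\ol{\eta})=\ol{g_{\epsilon}(\eta)}$.
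We also have $\ol{c_{\epsilon}(j_{1},j_{2};j)}=c_{\epsilon}(j_{1},j_{2};-1-j)$.

\subsection{Four-point case}
We fix $P=2bp>0$ and the signs $\epsilon,\epsilon'$, and put $\sigma=h_{P}-h_{1}-h_{2}-h_{0}$.
Consider the function
\[
g(x_{1},x_{2},y)=(x_{2}-x_{1})^{\sigma}g_{\epsilon}\Bigl(\frac{y-x_{1}}{x_{2}-x_{1}}\Bigr)
\]
of three points with charges $(\alpha_{1},\alpha_{2},-1/b)$.
We define $g'$ in the same way from $g'_{\epsilon'}$ and the charges $(\alpha_{4},\alpha_{3},-1/b)$.
In the coordinates
\[
\eta=y_{1}/z,\qquad\eta'=1/y_{2},
\]
the region \eqref{eq:region} is $0<|z|,|\eta|,|\eta'|<1$.
Pairing the two vectors level by level, we obtain the formal series
\begin{equation}
\label{eq:sewn}
\Phi^{\epsilon\epsilon'}_{P}=\eta'^{\,2h_{0}}\bigl(\ket{g'}(0,1,\eta'),\ket{g}(0,z,z\eta)\bigr)=z^{\sigma}\eta'^{\,2h_{0}}\sum_{N\geq0}z^{N}\Phi_{N}(\eta,\eta').
\end{equation}
By \eqref{eq:Ward}, each $\Phi_{N}$ is the image of $\Phi_{0}=g_{\epsilon}(\eta)g'_{\epsilon'}(\eta')$ under a differential operator with rational coefficients.
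The next lemma is the usual decoupling of a null vector~\cite{BPZ}.

\begin{lem}
\label{lem:null}
We have $\cB_{1}\Phi^{\epsilon\epsilon'}_{P}=\cB_{2}\Phi^{\epsilon\epsilon'}_{P}=0$.
\end{lem}

\begin{proof}
We use the following principle twice.
Suppose that a function $Y$ with values in $\prod_{N}\cV_{P}[N]$ has no level $0$ component, and that $L_{1}Y$ and $L_{2}Y$ are obtained from $Y$ by scalar differential operators.
Then $Y=0$, because its lowest non-zero component would be a singular vector, and $\cV_{P}$ is irreducible.

By homogeneity, $L_{0}\ket{g}=\cL_{0}\ket{g}$.
The function $Y=(L_{-1}-\cL_{-1})\ket{g}$ satisfies $L_{n}Y=\cL_{n}Y$ for $n\geq1$, and has no level $0$ component since $g$ is translation invariant.
Hence \eqref{eq:Ward} holds for all $n\geq-1$.

Let $\cB$ be the operator \eqref{eq:BPZ} for the two points $x_{1},x_{2}$, so that $\cB g=0$.
We put
\[
T=\sum_{m\geq2}y^{m-2}L_{-m},\qquad Y=(\cB+T)\ket{g}.
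\]
The Virasoro relations give
\begin{align*}
[L_{1},T]&=(y^{2}\partial_{y}+4y)T+3L_{-1},\\
[L_{2},T]&=(y^{3}\partial_{y}+6y^{2})T+5yL_{-1}+4L_{0}+\mathsf{c}/2.
\end{align*}
On the other hand, using $b^{2}(2+4h_{0})=-3$ and $(6b^{2}+4)h_{0}=-\mathsf{c}/2$, we compute
\begin{align*}
[\cB,\cL_{1}]&=4y\cB-3\cL_{-1},\\
[\cB,\cL_{2}]&=6y^{2}\cB-5y\cL_{-1}-4\cL_{0}-\mathsf{c}/2.
\end{align*}
Together, these give $L_{n}Y=(\cL_{n}+2(n+1)y^{n})Y$ for $n=1,2$.
The level $0$ component of $Y$ is $\cB g=0$, so $Y=0$.

Now take three points $w_{i}$ with weights $(\tilde h_{i})=(h_{4},h_{3},h_{0})$, and consider the functional
\[
\Lambda=\prod_{i}w_{i}^{-2\tilde h_{i}}\,\bigl(\ket{g'}(1/w_{1},1/w_{2},1/w_{3}),\,\cdot\,\bigr).
\]
For $n\geq-1$, it satisfies $\Lambda L_{-n}=-\cL^{w}_{-n}\Lambda$, where $\cL^{w}_{-n}$ acts on the $w_{i}$.
The cases $n=-1,0,1$ show that the series $\Lambda\ket{g}$ is infinitesimally M\"obius covariant in its six points.
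The cases $n\geq2$ give
\[
\Lambda T=\sum_{i}\Bigl(\frac{\tilde h_{i}}{(y-w_{i})^{2}}+\frac{1}{y-w_{i}}\partial_{w_{i}}\Bigr)\Lambda,
\]
expanded in powers of $y$.
Thus $\Lambda Y=0$ is the six-point BPZ equation at $y$.
Specializing the points gives $\cB_{1}\Phi^{\epsilon\epsilon'}_{P}=0$.
The second equation follows by exchanging the roles of $g$ and $g'$ through an inversion.
\end{proof}

\begin{prop}
\label{prop:blocks}
There is a unique series as in Definition~\ref{defn:block}.
Up to a constant of modulus one, it equals $\mu_{4}\Theta\Phi^{\epsilon\epsilon'}_{P}$.
\end{prop}

\begin{proof}
By \eqref{eq:zeros}, $y_{1}$ and $y_{2}$ are the roots of $\xi'x^{2}-(1+z(\xi+\xi'-1))x+z\xi$.
We may label them so that $\eta=\lambda\xi$ and $\eta'=\lambda\xi'$, where $\lambda=1+O(z)$ solves
\[
z\xi\xi'\lambda^{2}-(1+z(\xi+\xi'-1))\lambda+1=0.
\]
The Taylor coefficients of $\lambda$ in $z$ are polynomials in $\xi,\xi'$.
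We have $\mu_{4}=-\nu\xi'$, $2h_{0}=-1-\frac{3}{2b^{2}}$, and $\sigma-\frac{1}{2b^{2}}=\Delta_{j}-\Delta_{j_{1}}-\Delta_{j_{2}}$.
Substituting in $\Theta$, we find, up to a phase,
\begin{align}
\label{eq:Psi_Phi}
\mu_{4}\Theta\Phi^{\epsilon\epsilon'}_{P}={}&\frac{\nu}{\lambda}\,z^{\Delta_{j}-\Delta_{j_{1}}-\Delta_{j_{2}}}\Bigl(\frac{(1-z)(1-z\eta\eta')}{(1-z\eta)(1-z\eta')}\Bigr)^{1/(2b^{2})}\\
&\times\bigl(\eta(1-\eta)\eta'(1-\eta')\bigr)^{-1/(2b^{2})}\sum_{N\geq0}z^{N}\Phi_{N}(\eta,\eta').\notag
\end{align}
Expanded in $z$ at fixed $\xi,\xi'$, this has the form required in Definition~\ref{defn:block}.
It solves \eqref{eq:KZ} by Lemma~\ref{lem:null} and Proposition~\ref{prop:SoV}.

For uniqueness, suppose that two solutions first differ at order $N\geq1$, by $\varphi(\xi,\xi')\neq0$.
Then \eqref{eq:KZ} gives $b^{2}H_{12}\varphi=(\Delta_{j}-\Delta_{j_{1}}-\Delta_{j_{2}}+N)\varphi$, where
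\[
H_{12}=\xi(1-\xi)\partial_{\xi}^{2}-j_{1}(j_{1}+1)\frac{1-\xi}{\xi}-j_{2}(j_{2}+1)\frac{\xi}{1-\xi}.
\]
For generic $\xi'$, the continuation of $\varphi$ to $\xi=\infty$ is a sum of two terms, namely $\xi^{1/2\pm\ii p}$ times functions meromorphic at $\infty$, because this is true of $\psi_{\epsilon}$.
The operator $H_{12}$ preserves each of the two types.
The leading exponent $r=\frac12+m\pm\ii p$, $m\in\bZ$, of a non-zero term therefore satisfies
\[
r(r-1)=j(j+1)-N/b^{2}.
\]
The imaginary part of this equation gives $m=0$, and the real part then gives $N=0$, a contradiction.
\end{proof}

\section{Convergence and analytic continuation}
\label{sect:analytic}
The operators $\cB_{1}$ and $\cB_{2}$ do not depend on $P$.
This allows us to regard the whole family of blocks as a single solution with values in an $L^{2}$ space over the spectrum.

\subsection{Two lemmas on equations of heat type}
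In this subsection, $U\subset\bC^{d}$ is open and $R>0$.
The functions $A$, $B_{1},\dots,B_{d}$, $C$ are scalar and holomorphic in $(t,w)\in\{|t|<R\}\times U$.
We write $\theta_{t}=t\partial_{t}$.

The first lemma is a Cauchy--Kovalevskaya theorem of the Fuchsian type studied in~\cite{BG}.
As for the heat equation solved in the space direction, no part of the domain is lost.

\begin{lem}
\label{lem:series}
Let $E$ be a complex Banach space, $\beta\in\bC$, and let $f_{n}\colon U\to E$, $n\geq0$, be holomorphic.
If the formal series $f=\sum_{n}f_{n}(w)t^{n}$ satisfies
\begin{equation}
\label{eq:Fuchs}
\theta_{t}(\theta_{t}+\beta)f=t\Bigl(A\theta_{t}+\sum_{i}B_{i}\partial_{w_{i}}+C\Bigr)f,
\end{equation}
then it converges locally uniformly on $\{|t|<R\}\times U$.
\end{lem}

\begin{proof}
Fix $R'<R$ and a closed polydisk of radius $2\rho$ in $U$.
Let $U_{n}$ be the concentric polydisk of radius $\rho_{n}=\rho(1+(n+1)^{-1/2})$, and put
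\[
m_{n}=R'^{\,n}\sup_{U_{n}}\|f_{n}\|,\qquad S_{n}=m_{0}+\dots+m_{n}.
\]
Below, $K$ denotes constants independent of $n$.
The $q$-th Taylor coefficients in $t$ of $A$, $B_{i}$, $C$ are bounded by $KR'^{\,-q}$ on $U_{0}$.
Since $\rho_{n-1}-\rho_{n}\geq n^{-3/2}/K$, the Cauchy estimate gives
\[
\sup_{U_{n}}\|\partial_{w_{i}}f_{q}\|\leq Kn^{3/2}\sup_{U_{q}}\|f_{q}\|,\qquad q<n.
\]
Comparing the coefficients of $t^{n}$ in \eqref{eq:Fuchs}, we get $|n(n+\beta)|\,m_{n}\leq Kn^{3/2}S_{n-1}$.
Hence $S_{n}\leq(1+Kn^{-1/2})S_{n-1}$ for large $n$, and $m_{n}\leq Ke^{K\sqrt n}$.
The series thus converges uniformly for $t$ in compact subsets of $\{|t|<R'\}$ and $w$ in the polydisk of radius $\rho$.
\end{proof}

The second lemma concerns solutions that need not be holomorphic.

\begin{lem}
\label{lem:Holmgren}
Let $D$ be a distribution on $\{|t|<R\}\times U$ such that
\begin{equation}
\label{eq:heat}
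\partial_{t}^{2}D=\Bigl(A\partial_{t}+\sum_{i}B_{i}\partial_{w_{i}}+C\Bigr)D.
\end{equation}
If $D$ vanishes on $\{|t|<r\}\times U$ for some $r>0$, then $D=0$.
\end{lem}

\begin{proof}
Suppose that $(t_{0},w_{0})$ lies in the support of $D$.
Choose $\rho$ such that the closed ball of radius $\rho$ around $w_{0}$ lies in $U$, and put
\[
\phi=|t|^{2}+R^{2}\rho^{-2}|w-w_{0}|^{2}.
\]
The set $\{\phi\leq|t_{0}|^{2}\}$ is a compact subset of the domain.
Therefore $\phi$ attains its minimum over the support, at a point where $|t|\geq r$.
Near that point, $D$ vanishes on one side of the level surface of $\phi$.
The principal part of \eqref{eq:heat} is $\partial_{t}^{2}$, and $(\partial_{t}\phi)^{2}=\ol{t}^{\,2}\neq0$, so this surface is non-characteristic.
By Holmgren's theorem~\cite[Theorem~8.6.5]{Hor}, $D$ vanishes in a neighborhood of the point, a contradiction.
\end{proof}

\subsection{Convergence of the blocks}
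For signs $\epsilon,\epsilon'$ and $j=-\frac12+\ii p$, we put
\[
\omega_{\epsilon\epsilon'}(p)=c_{\epsilon}(j_{1},j_{2};j)\,c_{\epsilon'}(j_{4},j_{3};-1-j),\qquad E_{\epsilon\epsilon'}=L^{2}\bigl(\bR_{+},|\omega_{\epsilon\epsilon'}(p)|\,dp\bigr).
\]

\begin{prop}
\label{prop:convergence}
For almost every $p$, the series \eqref{eq:sewn} converges absolutely for $0<|z|,|\eta|,|\eta'|<1$.
As a function of $p$, its sum defines a holomorphic map from the universal cover of this region to $E_{\epsilon\epsilon'}$.
\end{prop}

\begin{proof}
We write $e=e_{\epsilon}$ and $e'=e'_{\epsilon'}$.
We first bound the leading coefficient in $\eta,\eta'$, and then recover the others from the BPZ equations.

We have $g=(y-x_{1})^{e}\tilde g$, where $\tilde g$ is holomorphic across $y=x_{1}$.
Conjugating $\cL_{n}$ by $(y-x_{1})^{e}$ adds to it the polynomial $e(y^{n+1}-x_{1}^{n+1})/(y-x_{1})$.
The conjugated operator restricts to $y=x_{1}$.
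By \eqref{eq:hat}, the restriction is the operator $\cL_{n}$ for two points with charges $(\hat\alpha_{\epsilon},\alpha_{2})$.
Therefore each component of $(y-x_{1})^{-e}\ket{g}$ is holomorphic across $y=x_{1}$, and the value there is $\ket{\hat g}$ with
\[
\hat g=(x_{2}-x_{1})^{h_{P}-h(\hat\alpha_{\epsilon})-h_{2}}.
\]
The same applies to $g'$.
It follows that
\[
\Phi^{\epsilon\epsilon'}_{P}=\eta^{e}\eta'^{\,e'+2h_{0}}F,\qquad F=\sum_{n,m\geq0}f_{nm}(z)\,\eta^{n}\eta'^{\,m},
\]
where each $z^{-\sigma}f_{nm}$ is a formal power series in $z$, and
\[
f_{00}=z^{e}\bigl(\ket{\hat g'}(0,1),\ket{\hat g}(0,z)\bigr).
\]
Let $r<1$, and let $z$ range over a compact subset of the universal cover of $\{0<|z|<r^{2}\}$.
The level $N$ component of $\ket{\hat g}$ is homogeneous of degree $h_{P}+N-h(\hat\alpha_{\epsilon})-h_{2}$, and $h_{P}$ is real and positive.
The Cauchy--Schwarz inequality thus gives
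\[
|f_{00}(z)|\leq K\,\bigl\|\ket{\hat g}(0,r)\bigr\|\,\bigl\|\ket{\hat g'}(0,r)\bigr\|
\]
with $K$ independent of $P$.
By \eqref{eq:hat}, the bound \eqref{eq:two_point_norm} applies to both vectors.
Together with Lemma~\ref{lem:constants} and the Cauchy--Schwarz inequality in $p$, it shows that the right-hand side belongs to $E_{\epsilon\epsilon'}$.
Hence $z^{-\sigma}f_{00}$ converges in $\bD$ for almost every $p$.
Moreover, $f_{00}$ is locally bounded, and hence holomorphic, as an $E_{\epsilon\epsilon'}$-valued function on the universal cover of $\bD\setminus\{0\}$.

We turn to the BPZ equations.
In the coordinates $(z,\eta,\eta')$, the operators $y_{1}\partial_{y_{1}}$, $y_{2}\partial_{y_{2}}$ and $z\partial_{z}$ in \eqref{eq:B1} become $\theta_{\eta}$, $-\theta_{\eta'}$ and $\theta_{z}-\theta_{\eta}$, respectively.
We obtain
\[
y_{1}^{2}\cB_{1}=b^{2}(\theta_{\eta}-e_{+})(\theta_{\eta}-e_{-})+\eta\mathcal{K},
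\]
where
\begin{align*}
\mathcal{K}={}&\frac{z}{1-z\eta}\theta_{\eta}-\frac{1-z}{(1-z\eta)(1-\eta)}(\theta_{z}-\theta_{\eta})-\frac{z(1-\eta')}{(1-z\eta)(1-z\eta\eta')}\theta_{\eta'}\\
&-\frac{(h_{4}-h_{1}-h_{2}-h_{3}-2h_{0})z}{1-z\eta}+\frac{h_{2}\eta}{(1-\eta)^{2}}+\frac{h_{3}z^{2}\eta}{(1-z\eta)^{2}}+\frac{h_{0}z^{2}\eta\eta'^{\,2}}{(1-z\eta\eta')^{2}}.
\end{align*}
The coefficients are holomorphic on $\bD^{3}$ and independent of $P$.
By Lemma~\ref{lem:null}, $F$ satisfies an equation of the form \eqref{eq:Fuchs} with $t=\eta$, $w=(z,\eta')$, and $\beta=\pm(1-2a_{1})\notin\bZ$.
The inversion $x\mapsto z/x$ exchanges $\eta$ with $\eta'$ and $(j_{1},j_{2})$ with $(j_{4},j_{3})$.
So $\cB_{2}$ gives an equation of the same form with $t=\eta'$ and $\beta=\pm(1-2a_{4})$.

The second equation involves derivatives in $\eta$ only through $\theta_{\eta}$, so it restricts to $\eta=0$.
The restriction expresses each $f_{0m}$ as a differential operator, with coefficients holomorphic on $\bD$ and independent of $P$, applied to $f_{00}$.
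By Lemma~\ref{lem:series}, $F|_{\eta=0}$ converges for $|\eta'|<1$.
The first equation expresses the coefficient of each $\eta^{n}$ in the same way in terms of $F|_{\eta=0}$.
By Lemma~\ref{lem:series} again, $F$ converges for $|\eta|,|\eta'|<1$.

With $E=E_{\epsilon\epsilon'}$, this proves the second assertion.
We can also apply the argument with $E=\bC$ to $z^{-\sigma}F$, at any $p$ for which $z^{-\sigma}f_{00}$ converges in $\bD$; removing $z^{\sigma}$ only shifts $\theta_{z}$ by a constant.
It shows that $z^{-\sigma}F$ is holomorphic on $\bD^{3}$.
Its Taylor series in $z$ converges absolutely there, which is the first assertion.
\end{proof}

\subsection{The bootstrap formula}
Let
\[
Z(z,y_{1},y_{2})=\bigl\langle V_{\alpha_{1}}(0)V_{\alpha_{2}}(z)V_{\alpha_{3}}(1)V_{\alpha_{4}}(\infty)V_{-1/b}(y_{1})V_{-1/b}(y_{2})\bigr\rangle .
\]

\begin{prop}
\label{prop:local}
In the region \eqref{eq:region},
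\begin{equation}
\label{eq:six}
b\,Z=\sum_{\epsilon,\epsilon'=\pm}\int_{0}^{\infty}\omega_{\epsilon\epsilon'}(p)\,\bigl|\Phi^{\epsilon\epsilon'}_{2bp}\bigr|^{2}\,\frac{dp}{2\pi}.
\end{equation}
\end{prop}

\begin{proof}
Choose $r$ with $|z|<r<1$, and dilate all six points by $1/r$.
We apply Theorem~\ref{thm:GKRV}(3) to
\[
x=(0,z/r,z\eta/r),\qquad x'=(0,r,r\ol{\eta'}),
\]
with charges $(\alpha_{1},\alpha_{2},-1/b)$ and $(\alpha_{4},\alpha_{3},-1/b)$.
Both total charges exceed $Q$ by \eqref{eq:range}.
By Proposition~\ref{prop:three},
\[
\kket{G_{Q+\ii P}}=\frac1b\sum_{\epsilon=\pm}c_{\epsilon}(j_{1},j_{2};j)\,\ket{g}\otimes\ol{\ket{g}},
\]
where $g$ is built from $g_{\epsilon}$ in each term, and similarly for $G'$.
The powers of $r$ cancel by homogeneity.
We conclude that $Z$ is the integral against $dP/(4\pi)$ of
\[
\frac{|z|^{2\sigma}|\eta'|^{4h_{0}}}{b^{2}}\sum_{N,\tilde N\geq0}\ \sum_{\epsilon,\epsilon'=\pm}\omega_{\epsilon\epsilon'}(p)\,z^{N}\Phi_{N}\,\ol{z^{\tilde N}\Phi_{\tilde N}},
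\]
with the $\Phi_{N}$ depending on $\epsilon,\epsilon'$ as in \eqref{eq:sewn}.
By Proposition~\ref{prop:convergence}, we may sum over $N,\tilde N$ and integrate separately for each pair of signs.
Since $dP=2b\,dp$, this gives \eqref{eq:six}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:convergence} and \eqref{eq:Psi_Phi} give the convergence of $\Psi^{\epsilon\epsilon'}_{j}$ and its continuation to \eqref{eq:region}.
By Propositions~\ref{prop:RT} and~\ref{prop:blocks}, formula \eqref{eq:bootstrap} is \eqref{eq:six} multiplied by $|\mu_{4}\Theta|^{2}$.

Fix $z_{0}$ with $0<|z_{0}|<1$.
A path of generic $\mu$ lifts to a path in
\[
\mathcal{Y}=\bigl\{(y_{1},y_{2})\in(\bC\setminus\{0,z_{0},1\})^{2}\bigm|y_{1}\neq y_{2}\bigr\},
\]
along which $\mu_{4}\Theta$ continues analytically.
It remains to continue the functions $\Phi^{\epsilon\epsilon'}$ and the identity \eqref{eq:six} along paths in $\mathcal{Y}$.

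Suppose that we are given $E_{\epsilon\epsilon'}$-valued holomorphic germs $\Phi^{\epsilon\epsilon'}$ in all three variables at a point $(z_{0},y_{1}^{0},y_{2}^{0})$, which are annihilated by $\cB_{1},\cB_{2}$ and satisfy \eqref{eq:six}.
Let $D_{1}\times D_{2}$ be any bidisk centered at $(y_{1}^{0},y_{2}^{0})$ whose closure lies in $\mathcal{Y}$.
We claim that the germs extend, with the same properties, to $D_{0}\times D_{1}\times D_{2}$ for a small disk $D_{0}$ around $z_{0}$.

First take $t=y_{1}-y_{1}^{0}$ and $w=(z,y_{2})\in D_{0}\times D_{2}^{*}$, where $D_{2}^{*}$ is a small disk around $y_{2}^{0}$.
The equation $\cB_{1}\Phi^{\epsilon\epsilon'}=0$ has the form \eqref{eq:heat}, with coefficients holomorphic for $y_{1}\in D_{1}$.
Multiplied by $t^{2}$, it takes the form \eqref{eq:Fuchs} with $\beta=-1$.
Lemma~\ref{lem:series} therefore extends $\Phi^{\epsilon\epsilon'}$ to $D_{0}\times D_{1}\times D_{2}^{*}$.
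Both BPZ equations persist by analyticity.

Let $D$ be the difference of the two sides of \eqref{eq:six} on this set.
The right-hand side is a sum of bounded sesquilinear forms, each evaluated on the holomorphic function $\Phi^{\epsilon\epsilon'}$.
As $\cB_{1}$ contains only holomorphic derivatives, it annihilates this side.
It annihilates $Z$ by \eqref{eq:BPZ}.
Hence $\cB_{1}D=0$.
Since $D$ vanishes for small $t$, Lemma~\ref{lem:Holmgren} gives $D=0$.
Repeating both steps with $\cB_{2}$, $t=y_{2}-y_{2}^{0}$, and $w=(z,y_{1})\in D_{0}\times D_{1}$ proves the claim.

Along a compact path in $\mathcal{Y}$, the bidisks can be chosen with a fixed radius.
Starting from Proposition~\ref{prop:local}, we thus reach the end of the path in finitely many steps.
The same applications of Lemma~\ref{lem:series} with $E=\bC$ continue the individual blocks for almost every $p$.
The two continuations agree almost everywhere, since they are given by the same Taylor series.
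Finally, the absolute convergence in \eqref{eq:bootstrap} is the statement that the continued function takes values in $E_{\epsilon\epsilon'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crossing}]
The map $x\mapsto1-x$ exchanges $0$ and $1$, fixes $\infty$, and sends $(z,y_{1},y_{2})$ to $(1-z,1-y_{1},1-y_{2})$.
It preserves $|\Theta|$ and the Liouville correlation function in \eqref{eq:RT}.
Hence $\Omega_{4}$ has the stated symmetry.
Under the additional assumptions, Theorem~\ref{thm:main} applies to both orderings of the fields.
\end{proof}

\end{document}
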